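\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Entropy of billiards in general tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, we prove Pesin's entropy formula for all piecewise $C^{2,\alpha}$ billiard tables and for arbitrary convex scatterers, and Ruelle's inequality with an explicit finite bound for all tables of finite total curvature. We also construct a planar table of infinite Liouville entropy whose boundary is $C^{1,\alpha}$ for every $\alpha<1$.
\end{abstract}

\maketitle

\section{Introduction}

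The metric entropy of a billiard is almost always studied through its Lyapunov exponents. The passage from one to the other rests on Ruelle's inequality \cite{Ruelle} and Pesin's formula \cite{Pesin}, so it is a basic problem to decide for which tables these are valid.

Let $T$ preserve a probability measure $\mu$. For a countable partition $\xi$, let $\xi(x)$ be the atom containing $x$, and put $H_\mu(\xi)=-\sum_{Z\in\xi}\mu(Z)\log\mu(Z)$ and $\xi_0^n=\bigvee_{j=0}^nT^{-j}\xi$. Then
$$h_\mu(T)=\sup_{H_\mu(\xi)<\infty}h_\mu(T,\xi),\qquad h_\mu(T,\xi)=\lim_{n\to\infty}\frac1nH_\mu(\xi_0^n).$$

For a matrix $B$ with singular values $s_j$, put $\|B^\wedge\|=\prod_j\max\{1,s_j\}$. This is the norm of $B$ on the full exterior algebra, so it is submultiplicative. Let $A$ be the derivative of $T$ and $A^n(x)=A(T^{n-1}x)\cdots A(x)$. If $\log\|A^{\pm1}\|\in L^1(\mu)$, the theorems of Oseledets \cite{Oseledets} and Kingman provide Lyapunov exponents $\lambda_j(x)$, counted with multiplicity, and
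\begin{equation}\label{chi}
\frac1n\log\|(A^n)^\wedge\|\longrightarrow\chi:=\sum_j\max\{\lambda_j,0\}\qquad\text{a.e. and in }L^1(\mu).
\end{equation}
For a $C^1$ diffeomorphism of a closed manifold one has $h_\mu(T)\le\int\chi\,d\mu$. If it is $C^{1,\alpha}$ and $\mu$ is a volume, then
\begin{equation}\label{PF}
h_\mu(T)=\int\chi\,d\mu .
\end{equation}

Billiard maps, however, are in general discontinuous and have unbounded derivatives. For smooth dispersing and semi-dispersing tables the entropy formula goes back to Sinai \cite{Sinai}; see also \cite{Wojtkowski,Chernov97}. Katok and Strelcyn, with Ledrappier and Przytycki, proved (\ref{PF}) for maps whose derivatives are controlled by the distance to a thin singular set \cite{KS}. They verified their hypotheses for a large class of planar tables, subject to restrictions on inflections and flat points, and left open the case of an arbitrary table with $C^\infty$ boundary. The inequality of Liao and Qiu \cite{LQ} also assumes a distortion bound in terms of the distance to the singular set. For a general convex body such hypotheses are unavailable, since corners may be dense in the boundary.

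The closest recent work is that of Bru\'e, Colombo and Johansson. They prove Ruelle's inequality for absolutely continuous measures and maps satisfying $d(Tx,Ty)\le e^{g(x)+g(y)}d(x,y)$ with $g\in L^p$ \cite{BCJ1}. They prove (\ref{PF}) on tori under an analogous $C^{1,\alpha}$ condition, for densities bounded above and below \cite{BCJ2}. These are conditions on the map. In this paper we work with conditions on the table alone.

Let $d\ge2$ and $m=d-1$. A \emph{wall} is a set $\{(a,u(a)):|a|\le r\}\subset\R^d$ of diameter less than $1$, written in some Cartesian coordinates, where $u:\R^m\to\R$ is Lipschitz. A \emph{table} is an open set $Q\subset\R^d/\Z^d$ whose boundary is covered by the projections of finitely many walls. Bounded Euclidean domains are included by rescaling. Let $\Sigma$ be the set of pairs $(q,\nu)$, where $q\in\partial Q$ and $\nu$ is a unit normal pointing into $Q$, and let $\sigma$ be the area measure on $\Sigma$. We denote by $V$ the volume of $Q$, and we assume that $S=\sigma(\Sigma)>0$. The phase space and the Liouville measure are
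$$M=\{(q,\nu,v)\in\Sigma\times S^{d-1}:\ip v\nu>0\},\qquad d\mu=\frac{\ip v\nu}{\omega_{d-1}S}\,d\sigma\,dv,$$
where $\omega_j$ is the volume of the unit ball of $\R^j$. The billiard map $T$ moves $q$ to the first point $q_1=q+\tau v$ of $\partial Q$ with $\tau>0$, and replaces $v$ by $v_1=v-2\ip v{\nu_1}\nu_1$. We consider three conditions.
\smallskip

(A) {\it Finite total curvature}: for each wall, the distributional Hessian $D^2u$ is a locally finite measure. Its absolutely continuous part has a density $\nabla^2u$, which defines principal curvatures $\kappa_1,\dots,\kappa_m$ almost everywhere, and
$$\mathcal K=\int_\Sigma\sum_j|\kappa_j|\,d\sigma<\infty .$$

(B) {\it H\"older curvature}: (A) holds, and there is $0<\alpha\le1$ such that each wall admits a function $g\ge1$ with $\log g\in L^1_{\rm loc}$ and
$$|\nabla u(a')-\nabla u(a)-\nabla^2u(a)(a'-a)|\le(g(a)+g(a'))\,|a'-a|^{1+\alpha}$$
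for all $a,a'$ outside a null set with $|a'-a|\le1$.
\smallskip

(C) {\it Convex scatterers}: $Q$ is a union of components of the complement of the projections of finitely many convex bodies, which may overlap.

\begin{remark}
Nothing is assumed about the way the walls meet. Convex functions satisfy (A). Hence (A) holds inside every convex body, and (C) implies (A). Condition (A) also holds if $\partial Q$ lies in finitely many compact $C^{1,1}$ hypersurfaces, possibly with boundary. If these are $C^{2,\alpha}$, then (B) holds with $g$ constant.
\end{remark}

\begin{theorem}\label{upper}
If $Q$ satisfies (A), then $T$ has an approximate derivative $A$ almost everywhere, $\log\|A^{\pm1}\|\in L^1(\mu)$, and
$$h_\mu(T)\le\int\chi\,d\mu\le\frac{2\sqrt{\pi(d-1)V\mathcal K}}{S}.$$
In every convex body of $\R^d$ one has $h_\mu(T)\le2\sqrt{\pi(d-1)}$.
\end{theorem}

\begin{theorem}\label{formula}
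If $Q$ satisfies (B) or (C), then Pesin's formula (\ref{PF}) holds. In particular it holds for every bounded domain with $C^\infty$ boundary.
\end{theorem}

\begin{theorem}\label{infinite}
There is a planar table, bounded by a simple closed curve of class $C^{1,\alpha}$ for every $\alpha<1$, for which $h_\mu(T)=\infty$.
\end{theorem}

Thus $C^{1,1}$ is the exact threshold for finite entropy on the H\"older scale. The infinite entropy examples in \cite{Chernov91,Burago} concern topological entropy rather than the Liouville measure. We do not know whether (A) alone implies (\ref{PF}).

There are three obstacles. First, the set of tangent and corner trajectories may be very complicated. In Section \ref{sec2} we avoid estimating it, by building a partition of finite entropy that records both ends of each chord. Second, the derivative exists only relative to the atoms of this partition, and under (C) it has no H\"older continuity. Sections \ref{sec3} and \ref{sec4} estimate the entropy in this situation. The upper bound and case (B) adapt the arguments of Ruelle \cite{Ruelle} and Ma\~n\'e \cite{Mane}, as do \cite{BCJ1,BCJ2}; in case (C) convexity replaces distortion control. Third, Lyapunov exponents are not available for Theorem \ref{infinite}. In Section \ref{sec5} we show directly that each collision carries information from one scale to the next.

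\section{Construction of a partition along chords}\label{sec2}

The letter $C$ denotes constants depending only on the table and its walls.

We first check that $T$ is well defined. Two Lipschitz graphs have the same tangent hyperplane at $\mathcal H^m$-almost every common point. So at almost every $q\in\partial Q$ all walls through $q$ have a common tangent hyperplane. At such a point, the directions on one side of the hyperplane either all enter $Q$ or all fail to do so. Fix $v$ and lift $Q$ to $\R^d$. By the area formula for the projection along $v$, almost every line parallel to $v$ meets $\partial Q$ transversally, in a discrete set of such points. Moreover, $\ip v\nu^+d\sigma$ is the integral over these lines of the counting measure on the initial points of the chords of $Q$, and $\ip{-v}\nu^+d\sigma$ counts terminal points in the same way. The chords are disjoint, so $\int\tau\ip v\nu^+d\sigma\le V$, and
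\begin{equation}\label{free}
\int\tau\,d\mu\le\frac{d\,\omega_dV}{\omega_{d-1}S}.
\end{equation}
Hence $\tau<\infty$ almost everywhere, and passing from initial to terminal points is a measure preserving bijection modulo null sets. So is the reflection. Thus $T$ is invertible and preserves $\mu$. We discard invariant null sets without comment.

The following lemma is essentially due to Ma\~n\'e \cite{Mane}. As in \cite{LQ}, we will apply it to a weight combining several quantities with integrable logarithm.

\begin{lemma}\label{mane}
Let $\Phi:M\to\R^p$ and $F:M\to[1,\infty)$ be measurable, with $|\Phi|\le F$ and $\log F\in L^1(\mu)$. There is a countable partition $\eta$ with $H_\mu(\eta)<\infty$ such that
$$F(y)\le2F(x),\qquad|\Phi(y)-\Phi(x)|\le1/F(x)\qquad\text{for }y\in\eta(x).$$
\end{lemma}

\begin{proof}
Put $E_s=\{2^{s-1}\le F<2^s\}$ for $s\ge1$, so that $\sum s\mu(E_s)<\infty$. Cut the ball of radius $2^s$ in $\R^p$ into at most $C_p4^{sp}$ sets of diameter at most $2^{-s}$, and pull them back to $E_s$ by $\Phi$. Since $\sum2^{-s}=1$, Jensen's inequality gives $H_\mu(\{E_s\})\le\sum\mu(E_s)\log2^s$. Therefore $H_\mu(\eta)\le\sum\mu(E_s)\log(2^sC_p4^{sp})<\infty$.
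\end{proof}

Assume (A) until the end of Section \ref{sec4}. We need pointwise inequalities of Bojarski--Haj\l asz type \cite{BH}.

\begin{lemma}\label{bv}
For each wall there are a set $E\subset\R^m$ of full measure and a function $G\ge1$ with $\log G\in L^1_{\rm loc}$ such that $|\nabla^2u|\le CG$ on $E$ and, for $a,a'\in E$ with $|a'-a|\le1$,
\begin{align}
|u(a')-u(a)-\nabla u(a)\cdot(a'-a)|&\le C(G(a)+G(a'))|a'-a|^2,\label{bv1}\\
|\nabla u(a')-\nabla u(a)|&\le C(G(a)+G(a'))|a'-a|.\label{bv2}
\end{align}
Moreover, if $a'\to a$ in $E$ with $G(a')$ bounded, then
\begin{equation}\label{bv3}
\nabla u(a')-\nabla u(a)-\nabla^2u(a)(a'-a)=o(|a'-a|).
\end{equation}
\end{lemma}

\begin{proof}
Let $G(a)=1+\sup_{0<r\le2}r^{-m}|D^2u|(B(a,r))$. The maximal inequality shows that $G$ is locally in weak $L^1$, so $\log G\in L^1_{\rm loc}$. Differentiation of measures gives $|\nabla^2u|\le CG$ almost everywhere.

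Let $a$ be a Lebesgue point of $\nabla u$, and let $p_a$ be the affine Taylor polynomial of $u$ at $a$. Summing the Poincar\'e inequality over the balls $B(a,2^{-j}r)$, we find that the mean of $|\nabla u-\nabla u(a)|$ over $B(a,r)$ is at most $CG(a)r$ for $r\le2$. By integration along rays, the mean of $|u-p_a|$ is at most $CG(a)r^2$. Now take two such points and $r=|a'-a|$. The affine function $p_a-p_{a'}$ has mean modulus at most $C(G(a)+G(a'))r^2$ on $B(a',r)$. This bounds its value at $a'$ and $r$ times its gradient, which proves (\ref{bv1}) and (\ref{bv2}).

For each integer $t$, the restriction of $\nabla u$ to the Lebesgue points in $\{G\le t\}$ is therefore Lipschitz. It has a Lipschitz extension, which is differentiable almost everywhere. At density points its derivative is the approximate derivative of $\nabla u$, which equals $\nabla^2u$ almost everywhere \cite[Theorem 3.83]{AFP}. This proves (\ref{bv3}).
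\end{proof}

Under (B) we replace $G$ by $G+g$.

Next we choose coordinates. Append to the list of walls a copy of each with the last coordinate axis reversed. Assign to $(q,\nu)$ the first wall which contains a lift $(a,u(a))$ of $q$ and has upward normal $\nu$ there. From now on $q$ denotes this lift. Divide $S^{d-1}$ into two hemispheres and parametrize each by a stereographic coordinate $b$ in the unit ball of $\R^m$. This gives finitely many charts $x=(a,b)$, whose ranges we place at mutual distance greater than $1$. In this way $M$ becomes a bounded Borel subset of $\R^D$, $D=2m$, on which $\mu$ has bounded density.

For $x\in M$ put $c=\ip v\nu$ and $G(x)=G(a)$. Let $K$ be the shape operator, that is, the derivative of $\nu$ computed from $\nabla^2u$. It is symmetric on $\nu^\perp$ with eigenvalues $\kappa_j$, and we set $K\nu=0$. A subscript $j$ refers to the point $T^jx$. Then
$$q_1=q+\tau v+\mathbf k,\qquad\mathbf k\in\Z^d,\quad|\mathbf k|\le C+\tau .$$
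For a large constant $C_0$ define
$$W(x)=C_0\,\frac{G(x)G(Tx)(1+\tau)}{c\,c_1}.$$
By (\ref{free}), Lemma \ref{bv} and the invariance of $\mu$, we have $\log W\in L^1(\mu)$. Let $\eta$ be the partition given by Lemma \ref{mane} for
$$\Phi(x)=(x,\,Tx,\,\mathbf k),\qquad F=W^3 .$$
Since $Tx$ is one of the entries of $\Phi$, two chords in the same atom have nearby terminal points, whatever obstacles they pass on the way.

\begin{lemma}\label{regular}
There are invertible matrices $A(x)$ and a function $L\ge2$, constant on the atoms of $\eta$, with $\log L\in L^1(\mu)$, such that for $x'\in\eta(x)$
\begin{gather}
\|A(x)^{\pm1}\|\le L(x),\qquad|Tx'-Tx|\le L(x)|x'-x|,\label{R1}\\
Tx'-Tx-A(x)(x'-x)=o(|x'-x|)\quad\text{as }x'\to x\text{ in }\eta(x).\label{R2}
\end{gather}
Under (B) we also have
\begin{equation}\label{R3}
|Tx'-Tx-A(x)(x'-x)|\le L(x)|x'-x|^{1+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
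Write $\Delta q=q'-q$, and similarly for other quantities. Let $O_W(t)$ denote a term bounded by $CW(x)^Ct$. The points $x,x'$ lie in one chart, and so do $Tx,Tx'$. Also $\mathbf k'=\mathbf k$, $W(x')\le2W$ and $|\Delta q_1|\le CW^{-3}$.

Step 1: the flight. Let $Pw=w+c_1^{-1}\ip w{\nu_1}v$ be the projection onto $\nu_1^\perp$ along $v$. Since $\Delta q_1=\Delta q+\tau'\Delta v+(\Delta\tau)v$, we have
$$P\Delta q_1=P(\Delta q+\tau'\Delta v).$$
By (\ref{bv1}) at the terminal point, if $C_0$ is large,
$$|\Delta q_1-P\Delta q_1|=c_1^{-1}|\ip{\Delta q_1}{\nu_1}|\le CW^2|\Delta q_1|^2\le\tfrac12|\Delta q_1|.$$
Hence $\Delta q_1=O_W(|\Delta x|)$. As $|\Delta\tau|\le|\Delta q|+|\Delta q_1|$, the same two formulas now give
$$\Delta q_1=P(\Delta q+\tau\Delta v)+O_W(|\Delta x|^2).$$

Step 2: the reflection. The normal is a smooth function of $\nabla u$, so (\ref{bv2}) gives $\Delta\nu_1=O_W(|\Delta x|)$. Since $G(Tx')\le2W$, (\ref{bv1}) and (\ref{bv3}) give $\Delta\nu_1=K_1\Delta q_1+o(|\Delta x|)$. Under (B) this remainder is $O_W(|\Delta x|^{1+\alpha})$. The velocity $v_1$ is a polynomial in $(v,\nu_1)$, so $\Delta v_1$ has a linear expansion with the same kind of remainder.

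Step 3: the linear part. The chart differentials identify $\R^D$ with $\nu^\perp\times v^\perp$, and they and their inverses are bounded. By (\ref{bv1}), linearizing the charts costs $O_W(|\Delta x|^2)$. If $U$ is the reflection in $\nu_1^\perp$, the linear part $A(x)$ is
$$\dot q_1=P(\dot q+\tau\dot v),\qquad\dot v_1=U(\dot v+2c_1P^*K_1\dot q_1).$$
Replace $\dot q$ by its orthogonal projection $J$ onto $v^\perp$. This change of variables has norm at most $1$, and its inverse has norm at most $1/c$. In the variables $(J,\dot v)\in v^\perp\times v^\perp$ the map $A(x)$ takes the classical form
\begin{equation}\label{jacobi}
\begin{pmatrix}U&0\\0&U\end{pmatrix}
\begin{pmatrix}I&0\\R&I\end{pmatrix}
\begin{pmatrix}I&\tau I\\0&I\end{pmatrix},\qquad R=2c_1P^*K_1P .
\end{equation}
Thus $\|A^{\pm1}\|=O_W(1)$. It remains to let $L$ be the supremum of $CW^C$ over the atom.
\end{proof}

By (\ref{R2}), $A(x)$ is the approximate derivative of $T$ at each density point of an atom. By the chain rule, (\ref{R1}) and (\ref{R2}) hold for $T^n$ with the partition $\eta_0^{n-1}$, the matrix $A^n$ and the function $\prod_{j<n}L\circ T^j$.

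\section{Upper estimates on entropy}\label{sec3}

{\bf (1) Estimate by the exponents}.
Let $\mathcal D_k$ be the finite partition of $M$ by dyadic cubes of side $2^{-k}$. These partitions increase to the Borel $\sigma$-algebra, so $h_\mu(T^n)=\lim_kh_\mu(T^n,\mathcal D_k)$. For fixed $n$,
\begin{align*}
h_\mu(T^n,\mathcal D_k)&\le H_\mu(T^{-n}\mathcal D_k\mid\mathcal D_k)\\
&\le H_\mu(\eta_0^{n-1}\mid\mathcal D_k)+H_\mu(T^{-n}\mathcal D_k\mid\mathcal D_k\vee\eta_0^{n-1})=:\mathrm I+\mathrm{II}.
\end{align*}
Since $\eta_0^{n-1}$ has finite entropy, $\mathrm I\to0$ as $k\to\infty$.

Let $N_k(x)$ be the number of cubes of side $2^{-k}$ meeting $T^n(\mathcal D_k(x)\cap\eta_0^{n-1}(x))$. Then $\mathrm{II}\le\int\log N_k\,d\mu$. By (\ref{R1}), the functions $\log N_k$ are dominated by the integrable function $C+D\sum_{j<n}\log L\circ T^j$. By (\ref{R2}), for each $x$ and all large $k$, the above image lies within distance $2^{-k}$ of the ellipsoid $T^nx+A^n(x)\bar B(0,\sqrt D\,2^{-k})$. Comparing volumes, we get
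$$\limsup_{k\to\infty}N_k(x)\le C_D\|(A^n(x))^\wedge\|,$$
where $C_D$ depends only on $D$. Fatou's lemma now yields
\begin{equation}\label{ruelle}
nh_\mu(T)=h_\mu(T^n)\le\log C_D+\int\log\|(A^n)^\wedge\|\,d\mu .
\end{equation}

{\bf (2) Estimate of the exponents}.
Fix $s>0$ and use the norm $(|J|^2/s+s|\dot v|^2)^{1/2}$. This does not change the exponents, because $\log c\in L^1(\mu)$. In orthonormal coordinates the two shears in (\ref{jacobi}) have the symmetric off-diagonal blocks $sR$ and $\tau I/s$. The planar shear with parameter $t$ has singular values $\exp(\pm\operatorname{arsinh}(|t|/2))$, and $\operatorname{arsinh}(|t|/2)\le|t|/2$. Diagonalizing $R$ and using submultiplicativity, we obtain
\begin{equation}\label{shear}
\int\chi\,d\mu\le\frac12\int\Big(\frac{m\tau}s+s\|R\|_1\Big)d\mu,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. If $e_j$ and $\kappa_j$ are the principal directions and curvatures at $q_1$, then
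$$\|R\|_1\le2c_1\sum_j|\kappa_j|\,|P^*e_j|^2=\frac2{c_1}\sum_j|\kappa_j|\big(c_1^2+\ip{e_j}{v_1}^2\big).$$
The square of a coordinate has integral $\omega_d/2$ over a hemisphere. By invariance of $\mu$, it follows that $\int\|R\|_1\,d\mu\le2\omega_d\mathcal K/(\omega_{d-1}S)$. Moreover,
$$\frac{\omega_d}{\omega_{d-1}}=\int_{-\pi/2}^{\pi/2}\cos^d\theta\,d\theta\le\int_\R e^{-d\theta^2/2}\,d\theta=\sqrt{2\pi/d}.$$
Inserting (\ref{free}) in (\ref{shear}) and taking the infimum over $s$, we find
\begin{equation}\label{explicit}
\int\chi\,d\mu\le\frac{\omega_d}{\omega_{d-1}}\frac{\sqrt{2d(d-1)V\mathcal K}}S\le\frac{2\sqrt{\pi(d-1)V\mathcal K}}S .
\end{equation}

\begin{proof}[Proof of Theorem \ref{upper}]
The assertions about $A$ follow from Lemma \ref{regular}. Divide (\ref{ruelle}) by $n$ and use (\ref{chi}) to get the first inequality. The second is (\ref{explicit}).

Let $Q$ be the interior of a convex body. By Steiner's formula, its $t$-neighborhood has volume $V(t)=V+St+\frac12V''(0)t^2+O(t^3)$, and $V(t)^{1/d}$ is concave by the Brunn--Minkowski theorem \cite{Schneider}. This gives Minkowski's inequality $V\,V''(0)\le\frac{d-1}dS^2$. The map $(q,r)\mapsto q-r\nu(q)$, $0<r<t$, is injective. It is Lipschitz on each sublevel set of $G$ in a wall, with Jacobian $\prod_j(1+r|\kappa_j|)$. The area formula gives $V(t)\ge V+St+\frac12\mathcal Kt^2$. Thus $\mathcal K\le V''(0)$ and $V\mathcal K\le S^2$.
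\end{proof}

\section{Lower estimates on entropy}\label{sec4}

In both cases we bound the volume of the graph of $T^n$ over an atom, and then apply the following lemma.

\begin{lemma}\label{graph}
Let $\xi$ refine $\eta$, with $H_\mu(\xi)<\infty$. Let $\Lambda\subset M$ be measurable, $0<\theta\le1$ and $B<\infty$, and put $F_n(x)=(x,\theta^nT^nx)$. Suppose that for every $n\ge1$, and every intersection $Z$ of an atom of $\xi_0^n$ with $\Lambda\cap T^{-n}\Lambda$, there is a linear map $\Pi:\R^{2D}\to\R^D$ with $\|\Pi\|\le B$ and
$$|F_n(y)-F_n(x)|\le|\Pi(F_n(y)-F_n(x))|\qquad(x,y\in Z).$$
Then
$$h_\mu(T)\ge\int\chi\,d\mu-2\int_{M\setminus\Lambda}\chi\,d\mu+D\log\theta .$$
\end{lemma}

\begin{proof}
The set $F_n(Z)$ is a $1$-Lipschitz image of $\Pi F_n(Z)$, which lies in a ball of radius $CB$ in $\R^D$. Hence $\mathcal H^D(F_n(Z))$ is bounded independently of $n$ and $Z$.

On $Z$ the map $F_n$ is injective and Lipschitz. By (\ref{R2}), a Lipschitz extension has derivative $(I,\theta^nA^n)$ almost everywhere on $Z$. If $s_j$ are the singular values of $A^n$, its Jacobian is
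$$\prod_j(1+\theta^{2n}s_j^2)^{1/2}\ge\theta^{nD}\|(A^n)^\wedge\|.$$
As $\mu$ has bounded density, the area formula gives $\int_Z\theta^{nD}\|(A^n)^\wedge\|\,d\mu\le B'$, with $B'\ge1$ independent of $n$ and $Z$. Apply Jensen's inequality on each $Z$ and sum:
\begin{align*}
\int_{\Lambda\cap T^{-n}\Lambda}\log\big(\theta^{nD}\|(A^n)^\wedge\|\big)\,d\mu
&\le\sum_Z\mu(Z)\log\frac{B'}{\mu(Z)}\\
&\le\log B'+H_\mu(\xi_0^n)+\log2 .
\end{align*}
Divide by $n$ and use the $L^1$ convergence in (\ref{chi}). Since $\chi$ is nonnegative and invariant, its integral over the complement of $\Lambda\cap T^{-n}\Lambda$ is at most $2\int_{M\setminus\Lambda}\chi\,d\mu$.
\end{proof}

{\bf (1) Estimate under (B)}.
Fix $0<\vep<1/5$. Let $Y_\vep$ be the invariant set of Oseledets regular points with no exponent in $(0,4\vep]$. On $Y_\vep$ write $\R^D=E^u\oplus E^0$ for the splitting according to positive and nonpositive exponents, with projections $\pi^u_x,\pi^0_x$. For $w=w^u+w^0$ define the Lyapunov norm $|w|_x=\max\{|w^u|_x,|w^0|_x\}$ by
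$$|w^u|_x=\sum_{j\ge0}e^{3\vep j}|A^{-j}(x)w^u|,\qquad|w^0|_x=\sum_{j\ge0}e^{-\vep j}|A^j(x)w^0|,$$
where $A^{-j}(x)=A^j(T^{-j}x)^{-1}$. Then $|w|\le2|w|_x$ and
\begin{equation}\label{lyap}
|Aw^0|_{Tx}\le e^\vep|w^0|_x,\qquad e^{3\vep}|w^u|_x\le|Aw^u|_{Tx}\le(L(x)+e^{3\vep})|w^u|_x .
\end{equation}
Put $\ell(x)=\sup_{|w|=1}|w|_x$. Since $L+e^{3\vep}\le L^2$ and $\|A^{-1}\|\le L$, we have $\ell(Tx)\le L(x)^3\ell(x)$.

For $\ell_0\ge1$ let $\Lambda=\{x\in Y_\vep:\ell(x)\le\ell_0\}$. Following Ma\~n\'e \cite{Mane}, we choose the size of the atoms according to the return to $\Lambda$. Let $N$ be the first return time and $\beta=(1-e^{-\vep})/2$. On $\Lambda$ put
$$\hat L(x)=\prod_{0\le j<N(x)}L(T^jx),\qquad\rho(x)=\Big(\frac\beta{2\ell_0\hat L(x)^5}\Big)^{1/\alpha},$$
and put $\rho=1$ elsewhere. Kac's tower gives $\int_\Lambda\log\hat L\,d\mu\le\int\log L\,d\mu$, so $\log\rho\in L^1(\mu)$. The projections have norm at most $\ell_0$ on $\Lambda$. By Lemma \ref{mane} and a further finite subdivision, there is a partition $\xi$ of finite entropy, refining $\eta$ and $\{\Lambda,M\setminus\Lambda\}$, such that
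$$|y-x|\le\rho(x),\qquad\|\pi^u_y-\pi^u_x\|\le\frac1{8\ell_0}\qquad(x\in\Lambda,\ y\in\xi(x)).$$

Let $Z$ be as in Lemma \ref{graph}, let $x,y\in Z$, and put $w_j=T^jy-T^jx$. For $0\le j<n$, let $i\le j$ be the last time at which $T^ix\in\Lambda$, and write $\hat L=\hat L(T^ix)$. Then
$$|w_j|\le\hat L\rho(T^ix),\qquad L(T^jx)\le\hat L,\qquad\ell(T^{j+1}x)\le\ell_0\hat L^3 .$$
Thus (\ref{R3}) and the choice of $\rho$ give
\begin{equation}\label{pert}
|w_{j+1}-A(T^jx)w_j|_{T^{j+1}x}\le\beta|w_j|_{T^jx}.
\end{equation}
Set $\theta=e^{-2\vep}$, $s_j=\theta^j|w_j^0|_{T^jx}$ and $t_j=\theta^j|w_j^u|_{T^jx}$. Let $\Omega$ be the largest of all $s_j,t_j$ with $0\le j\le n$. By (\ref{lyap}) and (\ref{pert}),
$$s_{j+1}\le e^{-\vep}s_j+\beta\Omega,\qquad t_j\le e^{-\vep}t_{j+1}+\beta\Omega .$$
Iterating, we get $s_j\le s_0+\Omega/2$ and $t_j\le t_n+\Omega/2$. Hence $\Omega\le2\max\{s_0,t_n\}$, and
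$$\max\{|w_0|,\theta^n|w_n|\}\le4\ell_0\max\{|\pi^0_xw_0|,\ \theta^n|\pi^u_{T^nx}w_n|\}.$$
Fix $x_*\in Z$. Replacing the projections by $\pi^0_{x_*}$ and $\pi^u_{T^nx_*}$ changes the right side by at most half of the left side. The space $E^0(x_*)\times E^u(T^nx_*)$ has dimension $D$, and we identify it isometrically with $\R^D$. Then Lemma \ref{graph} applies with $\Pi=16\ell_0(\pi^0_{x_*}\oplus\pi^u_{T^nx_*})$ and $B=16\ell_0^2$. Letting $\ell_0\to\infty$, we obtain
\begin{equation}\label{lowB}
h_\mu(T)\ge\int\chi\,d\mu-2\int_{M\setminus Y_\vep}\chi\,d\mu-2D\vep .
\end{equation}

{\bf (2) Estimate under (C)}.
Cover the boundaries of the scatterers by graphs of concave functions, with the scatterer lying below the graph. Almost every $(q,\nu)$ is assigned to one of these walls rather than to a reversed copy. So two points in the same chart satisfy
\begin{equation}\label{convex}
\ip{q'-q}\nu\le0\le\ip{q'-q}{\nu'}.
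\end{equation}
We use a finite difference version of the classical monotone quadratic form of semi-dispersing billiards; see \cite{Wojtkowski,Chernov97} for the infinitesimal theory. Let $x,x'$ lie in one atom of $\eta_0^n$, and let $0\le j<n$. Since $\Delta q_{j+1}-\Delta q_j=\tau_j'v_j'-\tau_jv_j$, we have
$$\ip{\Delta q_{j+1}}{\Delta v_j}=\ip{\Delta q_j}{\Delta v_j}+\tfrac12(\tau_j+\tau_j')|\Delta v_j|^2 .$$
Since $v_{j+1}-v_j=2c_{j+1}\nu_{j+1}$ with $c_{j+1}>0$, (\ref{convex}) gives
$$\ip{\Delta q_{j+1}}{\Delta v_{j+1}}\ge\ip{\Delta q_{j+1}}{\Delta v_j}.$$
Consequently,
\begin{equation}\label{mono}
\frac12\sum_{j=0}^{n-1}(\tau_j+\tau_j')|\Delta v_j|^2\le\ip{\Delta q_n}{\Delta v_{n-1}}-\ip{\Delta q_0}{\Delta v_0}.
\end{equation}

For $\ell\ge1$ let $\Lambda_\ell=\{G\le\ell,\ \tau\ge1/\ell,\ \tau\circ T^{-1}\ge1/\ell\}$. If $x,x'\in\Lambda_\ell\cap T^{-n}\Lambda_\ell$, then (\ref{mono}) implies
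$$\max\{|\Delta v_0|,|\Delta v_{n-1}|\}\le\ell(|\Delta q_0|+|\Delta q_n|).$$
By (\ref{bv2}), $|\Delta v_n|\le|\Delta v_{n-1}|+4|\Delta\nu_n|\le|\Delta v_{n-1}|+C\ell|\Delta a_n|$. Therefore
$$|x'-x|+|T^nx'-T^nx|\le C\ell\,|(\Delta a_0,\Delta a_n)|.$$
So Lemma \ref{graph} applies with $\xi=\eta$ and $\theta=1$, taking for $\Pi$ the projection onto $(a_0,a_n)\in\R^D$ multiplied by $C\ell$. It gives
\begin{equation}\label{lowC}
h_\mu(T)\ge\int\chi\,d\mu-2\int_{M\setminus\Lambda_\ell}\chi\,d\mu .
\end{equation}

\begin{proof}[Proof of Theorem \ref{formula}]
The function $\chi$ is integrable, $\mu(Y_\vep)\to1$ as $\vep\to0$, and $\mu(\Lambda_\ell)\to1$ as $\ell\to\infty$. Hence (\ref{lowB}) or (\ref{lowC}) gives $h_\mu(T)\ge\int\chi\,d\mu$. Theorem \ref{upper} gives the reverse inequality.
\end{proof}

\section{Construction of a table with infinite entropy}\label{sec5}

The notation of this section is independent of that of Sections \ref{sec2}--\ref{sec4}. Positions and angles belong to $\R/\Z$, products carry the maximum metric, and $e(\psi)=(\cos2\pi\psi,\sin2\pi\psi)$. Put
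$$\delta_k=2^{-k^6},\quad N_k=\frac{2^{(k+1)^2}}{\delta_{k+1}},\quad\rho_k=2^{k^2}\delta_{k+1},\quad\beta_k=2^{-k^4},\quad L_k=\delta_kN_k .$$
Then $N_k\rho_k$ is an integer and $N_{k-1}\delta_k=2^{k^2}$. Using $(k+1)^6-2k^6+(k-1)^6\ge30k^4$, one checks that for large $k$
\begin{equation}\label{scales}
\delta_{k+1}\le\rho_k\le L_{k-1}\rho_k\le\beta_k\delta_k,\qquad\delta_k^{3/4}\le\beta_k,\qquad N_k\rho_{k+1}\le\beta_k .
\end{equation}

Let $g(t)=2\dist(t,\Z)$. This function carries the uniform law on $\R/\Z$ to the uniform law on $[0,1]$. Define a curve $\gamma$ by
$$\gamma'(s)=e(\vartheta(s)),\qquad\vartheta(s)=s+\sum_{k\ge k_0}\delta_k\,g(N_ks).$$
All $N_k$ are even, so $\gamma'(s+\frac12)=-\gamma'(s)$ and the curve closes up. For large $k_0$ it is $C^1$ close to a circle, hence a bi-Lipschitz embedding of $\R/\Z$. Let $Q$ be the domain it bounds.

The terms of index at most $k$ have a $4L_k$-Lipschitz sum, and the sum of the others lies in $[0,2\delta_{k+1}]$. For $\delta_{k+1}\le t\le\delta_k$ it follows that
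$$|\vartheta(s+t)-\vartheta(s)|\le(4L_k+3)\,t\le t\exp\big(C|\log t|^{5/6}\big),$$
because $\log L_k=O(k^5)$. Thus $\gamma\in C^{1,\alpha}$ for every $\alpha<1$.

Put $p(s,\psi)=\det(\gamma(s),e(\psi))$, so that $\partial_sp=\sin2\pi(\psi-\vartheta(s))$. In terms of the position $s$ and the outgoing direction $\psi$, we have $M=\{\partial_sp>0\}$ and $d\mu=\pi\,\partial_sp\,ds\,d\psi$. Let $\varphi(s,\psi)$ be the position of the next collision.

\begin{lemma}\label{flight}
For small $\vep>0$ there are a set $M_\vep\subset M$ with $\mu(M_\vep)\ge1-\vep$ and a measurable function $b$ on $M_\vep$ with $\vep^{16}\le|b|\le\vep^{-16}$ such that the following holds. If $z=(s,\psi)\in M_\vep$ and $z'=(s+\Delta s,\psi+\Delta\psi)$ with $|\Delta s|,|\Delta\psi|\le\vep^{16}$, then
$$|\varphi(z')-\varphi(z)-b(z)\Delta\psi|\le\vep^{-16}\big(|\Delta s|+|\Delta\psi|^{7/4}\big).$$
\end{lemma}

\begin{proof}
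The $C^1$ map $\mathcal L(s,\psi)=(\psi,p(s,\psi))$, defined on $(\R/\Z)^2$, gives the oriented line through $\gamma(s)$ with direction $\psi$. Its Jacobian is $|\partial_sp|$, and its set $\mathcal T$ of critical values consists of the tangent lines.

Step 1: the exceptional set. The set $\mathcal T$ is the union of two $\frac34$-H\"older curves, so it is covered by $Cr^{-4/3}$ balls of radius $r$. Hence its $r$-neighborhood has area at most $Cr^{2/3}$. By Rolle's theorem and the $\frac34$-H\"older continuity of $\partial_sp$,
\begin{equation}\label{rolle}
p(s,\psi)=p(\tilde s,\psi),\ \ \tilde s\ne s\quad\Longrightarrow\quad|\tilde s-s|\ge C^{-1}|\partial_sp(s,\psi)|^{4/3}.
\end{equation}
So a line has at most $Ct^{-4/3}$ preimages with $\partial_sp\ge t$. The area formula, with $t=r^{1/4}$, gives
$$\mu\{z:\dist(\mathcal Lz,\mathcal T)\le r\}\le\pi t+Ct^{-4/3}r^{2/3}\le Cr^{1/4}.$$
Take $r=\vep^5$, and let $M_\vep$ be the complement of this set.

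Step 2: the expansion. Let $z\in M_\vep$. Over the ball of radius $r/2$ about $\mathcal Lz$, the map $\mathcal L$ is a proper local diffeomorphism, hence a trivial finite covering. On its sheets $|\partial_sp|\ge r/C$, since a rotation about $\gamma(s)$ through an angle at most $C|\partial_sp|$ makes the line tangent. The sheets give all intersections of the line with $\gamma$. These are distinct and vary continuously, so their order along the line is constant. Therefore $\varphi$ is $C^1$ on the ball of radius $r/C$ about $z$. Differentiating $p(\varphi,\psi)=p(s,\psi)$, we get
$$\partial_s\varphi=\frac{\partial_sp(s,\psi)}{\partial_sp(\varphi,\psi)},\qquad\partial_\psi\varphi=-\frac{2\pi|\gamma(\varphi)-\gamma(s)|}{\partial_sp(\varphi,\psi)}.$$
Thus $|\nabla\varphi|\le C/r$, and $\partial_\psi\varphi$ is $\frac34$-H\"older with constant at most $Cr^{-3}=C\vep^{-15}$. By (\ref{rolle}), $|\partial_\psi\varphi|\ge r^{4/3}/C$. The lemma follows with $b(z)=\partial_\psi\varphi(z)$.
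\end{proof}

From now on we describe a collision by $x=(s,\psi)$, where $\psi$ is the \emph{incoming} direction. Then
$$Tx=(s_1,\psi_1),\qquad\psi_1=2\vartheta(s)-\psi,\quad s_1=\varphi(s,\psi_1).$$
In these coordinates $\mu$ has a continuous density on $(\R/\Z)^2$, and its $s$-marginal is uniform.

Let $x=(s,\psi)$ and $x^*=(s^*,\psi^*)$ be random points, each with law $\mu$. We call the pair \emph{$(k,t)$-good} if, possibly on a larger probability space, there is a uniform random variable $U\in\R/\Z$, independent of $x^*$, such that with probability at least $1-t$
\begin{equation}\label{good}
|x-x^*|\le\rho_k\qquad\text{and}\qquad|N_ks-U|\le\beta_k .
\end{equation}

\begin{lemma}\label{cascade}
For all sufficiently large $k$, if $(x,x^*)$ is $(k,t)$-good, then $(Tx,Tx^*)$ is $(k-1,\,t+2^{1-k})$-good.
\end{lemma}

\begin{proof}
Take $\vep=2^{-k}$. Put $b=b(s^*,\psi_1^*)$ if $(s^*,\psi_1^*)\in M_\vep$, and $b=1$ otherwise. Put $\Gamma=g(U)-g(N_ks^*)$ and
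$$U'=N_{k-1}s_1^*+2^{k^2+1}\,b\,\Gamma\pmod1 .$$
With probability at least $1-t-2^{-k}$, both (\ref{good}) and $(s^*,\psi_1^*)\in M_\vep$ hold. We work on this event.

Split the series for $\vartheta$ into the terms of index below, equal to and above $k$. By (\ref{good}) and (\ref{scales}),
$$\psi_1-\psi_1^*=2\delta_k\Gamma+O(L_{k-1}\rho_k+\beta_k\delta_k+\delta_{k+1})=2\delta_k\Gamma+O(\beta_k\delta_k).$$
This is $O(\delta_k)$, so Lemma \ref{flight} applies and gives
$$s_1-s_1^*=2b\,\delta_k\Gamma+O(2^{16k}\beta_k\delta_k).$$
For large $k$ we conclude that
$$|Tx-Tx^*|\le C2^{16k}\delta_k\le\rho_{k-1},\qquad|N_{k-1}s_1-U'|\le C2^{k^2+16k}\beta_k\le\beta_{k-1}.$$

Now consider the law of $U'$ on the whole probability space. Given $x^*$, it is the reduction modulo $1$ of the uniform law on an interval of length $2^{k^2+1}|b|\ge2^k$. Its total variation distance from the uniform law on $\R/\Z$ is therefore at most $2^{-k}$. By maximal coupling, conditionally on $x^*$, there is a uniform variable $U_1$, independent of $x^*$, which equals $U'$ with probability at least $1-2^{-k}$. This is the required variable.
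\end{proof}

Let $\mathcal P_n$ be the partition of $(\R/\Z)^2$ into dyadic squares of side $\rho_n$, so that $\mathcal P_{n+1}$ refines $\mathcal P_n$.

\begin{lemma}\label{gain}
For every integer $B\ge2$ there are a finite partition $\zeta$ and integers $n_0\ge l$ such that, for all $n\ge n_0$,
$$H_\mu(T^{-(n-l)}\zeta\mid\mathcal P_n)\ge\log B-1,\qquad H_\mu(T^{-(n-l)}\zeta\mid\mathcal P_{n+1})\le1 .$$
\end{lemma}

\begin{proof}
Choose $l$ so large that (\ref{scales}) and Lemma \ref{cascade} hold for $k\ge l$, and that $t=2^{2-l}+2B\beta_l$ satisfies $\log2+t\log B\le1$. By Fano's inequality, if two random labels in $\{1,\dots,B\}$ differ with probability at most $t$, then each has conditional entropy at most $1$ given the other. Divide $\R/\Z$ into $B$ equal arcs, and let $\iota(y)$ be the label of the arc containing $y$. Let $\zeta$ be the partition according to the value of $\iota(N_ls)$.

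Choose $x^*$ with law $\mu$, and then $x$ with law $\mu(\,\cdot\mid\mathcal P_n(x^*))$. Then $x$ has law $\mu$. Writing $T^jx=(s_j,\psi_j)$, we have
\begin{equation}\label{cond}
H_\mu(T^{-j}\zeta\mid\mathcal P_n)=H(\iota(N_ls_j)\mid x^*).
\end{equation}
Since the density of $\mu$ is continuous, the expected total variation distance between $\mu(\,\cdot\mid\mathcal P_n(x^*))$ and normalized Lebesgue measure on $\mathcal P_n(x^*)$ tends to $0$. Under the latter measure $N_ns$ is uniform, because $N_n\rho_n\in\Z$. So there is $n_0\ge l$ such that $(x,x^*)$ is $(n,2^{1-l})$-good for $n\ge n_0$. By Lemma \ref{cascade},
\begin{equation}\label{iter}
(T^jx,T^jx^*)\ \text{ is }(n-j,\,2^{2-l})\text{-good}\qquad(0\le j\le n-l).
\end{equation}

Take $j=n-l$. Since $T$ is invertible, the variable $U$ provided by (\ref{iter}) is independent of $x^*$, so $H(\iota(U)\mid x^*)=\log B$. It lies within $\beta_l$ of an endpoint of an arc with probability at most $2B\beta_l$. Hence $\iota(U)\ne\iota(N_ls_j)$ with probability at most $t$, and (\ref{cond}) gives the first inequality.

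For the second, construct the pair from $\mathcal P_{n+1}$ and keep $j=n-l$. By (\ref{iter}) and (\ref{scales}), $|N_ls_j-N_ls_j^*|\le N_l\rho_{l+1}\le\beta_l$ with probability at least $1-2^{2-l}$. The variable $N_ls_j^*$ is uniform, so $\iota(N_ls_j)\ne\iota(N_ls_j^*)$ with probability at most $t$. The latter label is a function of $x^*$, and (\ref{cond}) with $n+1$ in place of $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
For a finite partition $\xi$, the quantity
$$H_\mu(\xi\mid\mathcal P_n)-H_\mu(\xi\mid\mathcal P_{n+1})=H_\mu(\mathcal P_{n+1}\mid\mathcal P_n)-H_\mu(\mathcal P_{n+1}\mid\mathcal P_n\vee\xi)$$
does not decrease when $\xi$ is refined. Take $\zeta,l,n_0$ from Lemma \ref{gain}. For $n_0\le n\le J+l$, the partition $\zeta_0^J$ refines $T^{-(n-l)}\zeta$. Therefore
\begin{align*}
H_\mu(\zeta_0^J)&\ge\sum_{n=n_0}^{J+l}\Big(H_\mu(\zeta_0^J\mid\mathcal P_n)-H_\mu(\zeta_0^J\mid\mathcal P_{n+1})\Big)\\
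&\ge(J+l-n_0+1)(\log B-2).
\end{align*}
Dividing by $J$ and letting $J\to\infty$, we get $h_\mu(T)\ge\log B-2$. Since $B$ is arbitrary, $h_\mu(T)=\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BH} B. Bojarski and P. Haj\l asz, Pointwise inequalities for Sobolev functions and some applications, \emph{Studia Math.} 106 (1993), 77--92.

\bibitem{BCJ1} E. Bru\'e, M. Colombo and C. J. P. Johansson, Lyapunov exponents, entropy and mixing for DiPerna--Lions flows, arXiv:2510.02921.

\bibitem{BCJ2} E. Bru\'e, M. Colombo and C. J. P. Johansson, Pesin's entropy formula for non-smooth maps and flows, arXiv:2612.11268.

\bibitem{Burago} D. Burago, Semi-dispersing billiards of infinite topological entropy, \emph{Ergodic Theory Dynam. Systems} 26 (2006), 45--52.

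\bibitem{Chernov91} N. Chernov, Topological entropy and periodic points of two-dimensional hyperbolic billiards, \emph{Funktsional. Anal. i Prilozhen.} 25 (1991), no.~1, 50--57.

\bibitem{Chernov97} N. Chernov, Entropy, Lyapunov exponents, and mean free path for billiards, \emph{J. Statist. Phys.} 88 (1997), 1--29.

\bibitem{KS} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.

\bibitem{LQ} G. Liao and N. Qiu, Margulis--Ruelle inequality for general manifolds, arXiv:2011.05711.

\bibitem{Mane} R. Ma\~n\'e, A proof of Pesin's formula, \emph{Ergodic Theory Dynam. Systems} 1 (1981), 95--102.

\bibitem{Oseledets} V. I. Oseledets, A multiplicative ergodic theorem, \emph{Trans. Moscow Math. Soc.} 19 (1968), 197--231.

\bibitem{Pesin} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977), no.~4, 55--114.

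\bibitem{Ruelle} D. Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} 9 (1978), 83--87.

\bibitem{Schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sinai} Ya. G. Sinai, Dynamical systems with elastic reflections, \emph{Russian Math. Surveys} 25 (1970), no.~2, 137--189.

\bibitem{Wojtkowski} M. Wojtkowski, Measure theoretic entropy of the system of hard spheres, \emph{Ergodic Theory Dynam. Systems} 8 (1988), 133--153.

\end{thebibliography}

\end{document}
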